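\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
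\DeclareMathOperator{\Syz}{Syz}

\begin{document}
\title{Linear Spans and Minimal Elements\\ in Complete Intersection Liaison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em 2020 Mathematics Subject Classification:} Primary 14M06, 13C40;
Secondary 14H50, 14M12, 13A30

\section{Introduction}

Liaison by complete intersections is well understood in codimension two. Rao's
theorem describes the even liaison classes in terms of syzygy modules
\cite{rao}, and the work of Lazarsfeld and Rao \cite{LR} led to a description of
the members of each class. In higher codimension the classes are much smaller,
and it is hard to tell them apart. We refer to \cite{book} and \cite{MN} for
background.

The difficulty appears already for two skew lines in $\PP^4$. The liaison of
skew lines in $\PP^4$ was studied by Migliore in 1987 \cite{skew}. Every pair
of skew lines has the same Hartshorne--Rao module, and any two pairs are
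Gorenstein linked, by results of Hartshorne \cite{examples} and of Lesperance.
For complete intersection liaison (CI-liaison), the following was predicted.

\begin{conj*}[\cite{MN}, Conjecture 10.4]
Two pairs of skew lines in $\PP^4$ belong to the same CI-liaison class if and
only if they span the same hyperplane.
\end{conj*}

A second problem is to recognize the smallest members of a class. For a
subscheme $X\subset\PP^n$, let $e(X)$ be its index of speciality, and let
$d_1\le d_2\le\cdots$ be the degrees of the minimal generators of its ideal.
Lazarsfeld and Rao showed that a curve in $\PP^3$ is minimal in its even class
if $d_1\geq e(X)+4$, and is the only minimal curve if $d_1>e(X)+4$. They deduced
a conjecture of Harris: a general space curve of large degree can be linked only
to curves of larger degree and genus.

In this paper we prove the conjecture on skew lines, and we extend these results
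of Lazarsfeld and Rao to every codimension.

The closest earlier work in higher codimension concerns arithmetically
Cohen--Macaulay (ACM) schemes. Huneke and Ulrich \cite{HU} developed universal
linkage. They used it to obtain minimality properties of ACM schemes of
codimension $c$ with $(c-1)d_1\ge e(X)+n+1$, and in particular to show that such
schemes are not in the class of a complete intersection. Polini and Ulrich
\cite{PU} found ideals which contain all the members of their linkage class.
Johnson and Mantero \cite{JM} studied the sum of all ideals in the class of a
Cohen--Macaulay ideal. They showed that it is compatible with hypersurface
sections, and used it to distinguish many classes. Their hypersurface section
theorem is the Cohen--Macaulay counterpart of our first theorem.

Section~2 collects the tools. The main one is a procedure for lifting a chain of
links, with no Cohen--Macaulay hypothesis, to a one-parameter family whose
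generic member we can control. The idea of comparing an arbitrary chain with a
generic one by deformation is due to Huneke and Ulrich. We combine it with
Hartshorne's description of even liaison by linear equivalence on complete
intersections \cite{gendiv}. Section~3 contains the two main results.

\begin{thm*}
In a CI-liaison class of non-ACM subschemes of codimension $c$, the linear forms
which vanish on at least one member of the class span a vector space of
dimension at most $c-2$.
\end{thm*}

\begin{thm*}
Let $X\subset\PP^n$ be unmixed of codimension $c\ge2$, and assume that
\[
d_1+\dots+d_{c-1}\ \ge\ e(X)+n+1 .
\]
Then $X$ has the least degree in its even CI-liaison class. If the inequality is
strict, then no other member of the even class has the Hilbert function of $X$.
If it is strict and $X$ is reduced, then no other member has the degree of $X$.
\end{thm*}

Both numerical conditions are sharp in every codimension
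(Example~\ref{sharp}). Even for ACM schemes the hypothesis is weaker than that
of Huneke and Ulrich, since $(c-1)d_1$ is replaced by $d_1+\dots+d_{c-1}$.

Section~4 is devoted to applications. The first one contains the conjecture
above.

\begin{cor*}
Let $X,Y\subset\PP^n$ be non-ACM unmixed subschemes which have codimension two
in linear subspaces $L$ and $L'$, respectively. Then $X$ and $Y$ are CI-linked
in $\PP^n$ if and only if $L=L'$ and they are CI-linked in $L$.
\end{cor*}

\begin{cor*}
In characteristic zero, let $X\subset\PP^n$ be a general Brill--Noether curve of
degree $d$ and genus $g$. Assume that $n\ge7$, or that $n\ge4$ and $d\ge24$.
Then every other curve in the CI-liaison class of $X$ has degree greater than
$d$. If $d\ge g+n$, it also has arithmetic genus greater than $g$.
\end{cor*}

In particular, the statement conjectured by Harris for $\PP^3$ holds in every
$\PP^n$. We also give applications to determinantal schemes and to points.

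\section{Preliminaries}

Let $k$ be an algebraically closed field, $R=k[x_0,\dots,x_n]$ and
$\fm=(x_0,\dots,x_n)$. By a {\em subscheme} $X\subset\PP^n$ we mean one whose
saturated ideal $I_X$ is unmixed of height $c$, where $2\le c\le n$. The Hilbert
function of $R/I_X$ is denoted by $h_X$. We write $\ell$ for length and $\mult$
for multiplicity.

\begin{defn}
Two subschemes $X,Y$ are {\em directly linked} if there is an ideal
$\fc\subset I_X\cap I_Y$, generated by a regular sequence of $c$ forms, with
$\fc:I_X=I_Y$ and $\fc:I_Y=I_X$. They are {\em CI-linked} (resp.\ {\em evenly
linked}, {\em oddly linked}) if they are joined by a finite (resp.\ even, odd)
number of direct links. A {\em biliaison} from $X$ to $Y$ is an isomorphism
$I_X/\fa\to I_Y/\fa$, homogeneous of some degree, where
$\fa\subset I_X\cap I_Y$ is generated by a regular sequence of $c-1$ forms.
\end{defn}

Recall that every complete intersection $\fc\subsetneq I_X$ of height $c$ links
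$X$ directly to a subscheme, and that links preserve the ACM property
\cite{book}. The next lemma is due to Hartshorne (\cite{gendiv}, 4.4). We
include the short argument.

\begin{lemma}\label{bil}
Evenly linked subschemes are joined by a chain of biliaisons.
\end{lemma}

\begin{proof}
It suffices to treat the ideals $(\alpha):J$ and $(\beta):J$, where $J$ is
unmixed of height $c$ and $\alpha,\beta$ are regular sequences of $c$ forms in
$J$ which do not generate $J$. For $i=c,\dots,1$ choose a form
$\gamma_i\in\fm J$ which is regular modulo both
$(\alpha_1,\dots,\alpha_{i-1},\gamma_{i+1},\dots,\gamma_c)$ and
$(\beta_1,\dots,\beta_{i-1},\gamma_{i+1},\dots,\gamma_c)$. We can then pass from
$\alpha$ to $\gamma$ to $\beta$ by changing one form at a time. No intermediate
sequence generates $J$, since $J$ needs at least $c$ generators.

So we may assume that $(\alpha)=(\fa,f)$ and $(\beta)=(\fa,g)$. Put $B=R/\fa$.
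Evaluation at the regular element $f$ identifies $\Hom_B(JB,B)$ with
$fB:_BJB$, up to twist (see for instance \cite{KMNP}, Lemma 3.6). The same holds
for $g$. Hence $((\alpha):J)/\fa\cong((\beta):J)/\fa$ up to twist.
\end{proof}

\begin{defn}
For a homogeneous ideal $H$ of height $c$ in a polynomial ring $S$ over a field,
set
\[
b(H)=-\min\{j\mid \Ext^c_S(S/H,S)_j\ne0\}.
\]
The {\em index of speciality} of $X$ is
$e(X)=\max\{j\mid H^{\dim X+1}(\cI_X(j))\neq0\}$. By local duality,
$b(I_X)=e(X)+n+1$.
\end{defn}

We will deform the cones over our subschemes, and the deformations will not be
homogeneous. Let $t$ be a new variable, and put $D=k[t]_{(t)}$, $K=k(t)$ and
$S=K[x_0,\dots,x_n]$. We use the three regular local rings
\[
\wt A=R[t]_{(\fm,t)},\qquad A=\wt A/t\wt A=R_\fm,\qquad
A'=\wt A_\fp=S_{\fm S},
\]
where $\fp=\fm\wt A$. The maximal ideal of $A'$ is denoted by $\fn$, so that
$\gr_\fn A'=S$. For a proper ideal $I\subset A'$, let $I^*\subset S$ be its
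ideal of initial (lowest degree) forms. Thus $\gr_\fn(A'/I)=S/I^*$.

\begin{defn}
An {\em admissible deformation} of a subscheme $X$ of codimension $c$ is an
ideal $\wt I\subset\wt A$ whose image in $A$ is $I_XA$, such that $t$ is a
nonzerodivisor on both $\wt A/\wt I$ and
$\Ext^{c+1}_{\wt A}(\wt A/\wt I,\wt A)$. Its {\em generic fiber} is the ideal
$I'=\wt IA'$.
\end{defn}

\begin{rmk}\label{unmixed}
The constant deformation $I_X\wt A$ is admissible, by flat base change. Every
admissible deformation is unmixed of height $c$. Indeed, if $\fq$ is associated
to $\wt A/\wt I$, then $t\notin\fq$, and a minimal prime of $(\fq,t)$ is
associated to $\wt A/(\wt I,t)$, so it has height $c+1$. Hence $I'$ is either
the unit ideal or unmixed of height $c$.
\end{rmk}

\begin{lemma}\label{length}
Let $N$ be a finitely generated $\wt A$-module such that $N/tN$ has finite
length. Then $\ell_{A'}(N_\fp)\le\ell_A(N/tN)$.
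\end{lemma}

\begin{proof}
We have $\dim N\le1$, and we may assume that equality holds. Since
$\wt A/\fp=D$, the associativity formula gives
$\ell(N_\fp)\le\mult(t;N)\le\ell(N/tN)$.
\end{proof}

\begin{prop}\label{lift}
Let $\wt I$ be an admissible deformation of $X$, and let
$\phi:I_X/\fa\to I_Y/\fa$ be a biliaison, with $\fa=(f_1,\dots,f_{c-1})$. Choose
any lifts $\wt f_i\in\wt I$ of the $f_i$, and set
\[
\wt\fa=(\wt f_1,\dots,\wt f_{c-1}),\qquad \wt B=\wt A/\wt\fa,\qquad
\wt M=\wt I/\wt\fa .
\]
\begin{enumerate}
\item[(a)] The localization of $\phi$ at $\fm$ lifts to a homomorphism
$\wt M\to\wt B$.
\item[(b)] Every such lift $\Phi$ is injective, and its image is
$\wt J/\wt\fa$ for an admissible deformation $\wt J$ of $Y$.
\item[(c)] $\Ext^j_{\wt A}(\wt A/\wt J,\wt A)\cong
\Ext^j_{\wt A}(\wt A/\wt I,\wt A)$ for all $j>c$.
\end{enumerate}
\end{prop}

\begin{proof}
The sequence $t,\wt f_1,\dots,\wt f_{c-1}$ is regular. So $t$ is regular on
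$\wt B$, with quotient $B=A/\fa A$. Since $t$ is regular on $\wt A/\wt I$, we
have $\wt M/t\wt M=I_XA/\fa A$. For $j>c$, change of rings gives
\begin{equation}\label{ext}
\Ext^j_{\wt A}(\wt A/\wt I,\wt A)\cong
\Ext^{j-c+1}_{\wt B}(\wt A/\wt I,\wt B)\cong
\Ext^{j-c}_{\wt B}(\wt M,\wt B).
\end{equation}
Hence $t$ is a nonzerodivisor on $\Ext^1_{\wt B}(\wt M,\wt B)$, and
$\Hom(\wt M,\wt B)\to\Hom(\wt M,B)$ is surjective. This proves (a).

Let $\Phi$ be any lift. It is injective modulo $t$, so $\Phi(m)\in t\wt B$
implies $m\in t\wt M$. It follows that $\ker\Phi=t\ker\Phi$, whence
$\ker\Phi=0$. It also follows that $t$ is regular on the cokernel $\wt A/\wt J$
of $\Phi$. Modulo $t$ this cokernel is $A/I_YA$. Finally,
$\wt J/\wt\fa\cong\wt M$, so (\ref{ext}) and its analogue for $\wt J$ give (c).
The case $j=c+1$ shows that $\wt J$ is admissible.
\end{proof}

There are two choices in Proposition~\ref{lift}, and we will use both. We may
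replace $\Phi$ by $\Phi+\lambda\iota$, where $\iota$ is the inclusion and
$\lambda\in tk[t]$. We may also put the lifts $\wt f_i$ in general position in
the generic fiber, however special the $f_i$ are.

\begin{lemma}\label{general}
Let $\wt I$ be an admissible deformation of $X$, and let
$g_1,\dots,g_\mu$ generate $I'$. Let $f_1,\dots,f_r\in I_X$, with $r\le\mu$.
Then there are lifts $\wt f_i\in\wt I$ such that
$(\wt f_1,\dots,\wt f_r)A'$ is generated by elements of the form
\[
a_i=g_i+\sum_{j>r}m_{ij}g_j\qquad(1\le i\le r,\ m_{ij}\in A').
\]
\end{lemma}

\begin{proof}
Multiplying by units of $A'$, we may assume that $g_j\in\wt I$. Take any lifts
of the $f_i$, and write them as $\sum_j p_{ij}g_j$ with $p_{ij}\in A'$. Add
$\lambda g_i$ to the $i$-th lift, where $\lambda\in tk[t]$. Modulo $\fn$, the
determinant of $(p_{ij}+\lambda\delta_{ij})_{i,j\le r}$ is a monic polynomial in
$\lambda$ over $K$. As $tk[t]$ is infinite, we can choose $\lambda$ so that this
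matrix is invertible over $A'$. Multiplying by its inverse gives the $a_i$.
\end{proof}

\section{Linear Forms and Minimal Elements}

We begin with linear forms. Here only the choice of the $\wt f_i$ matters.

\begin{thm}\label{linear}
Let $X$ be a non-ACM subscheme of codimension $c$. Then
\[
\dim_k\sum_Y\,(I_Y)_1\le c-2,
\]
where $Y$ runs through the CI-liaison class of $X$.
\end{thm}

\begin{proof}
Suppose that $z_1,\dots,z_{c-1}$ are independent linear forms, each vanishing on
some member of the class. If $z\in(I_Y)_1$ is nonzero, we can link $Y$ by a
regular sequence consisting of $z$ and $c-1$ forms in $\fm I_Y$. The ideal of
the residual again contains $z$. So we may assume that all the members in
question are evenly linked to $X$. By Lemma~\ref{bil} there is a single chain of
biliaisons $X=X_0,X_1,\dots,X_N$ which passes through all of them.

Start with $\wt I_0=I_X\wt A$, and use Proposition~\ref{lift} to construct
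admissible deformations $\wt I_i$ of the $X_i$. Since $X$ is not ACM, part (c)
of that proposition shows that $\Ext^j_{A'}(A'/I_i',A')\ne0$ for some $j>c$,
whatever choices are made. Thus $I_i'$ is a proper ideal, unmixed of height $c$,
and is not a complete intersection. Let
\[
W_i=(I_i'+\fn^2)/\fn^2\subset S_1 .
\]
Then $\dim_KW_i\le c-2$. Otherwise $I_i'$ would contain $c-1$ members of a
regular system of parameters. Modulo these it would be an unmixed ideal of
height one in a regular local ring, hence principal, and $I_i'$ would be a
complete intersection.

We now make the choices so that $W_i\subset W_{i+1}$. Let $w=\dim W_i$. Take
generators $g_1,\dots,g_\mu$ of $I'_i$ such that $g_1,\dots,g_w$ give a basis of
$W_i$ and the others lie in $\fn^2$. Choose the lifts of the regular sequence of
the next biliaison by Lemma~\ref{general}, with $r=c-1$. The resulting elements
$a_1,\dots,a_w$ belong to $I'_{i+1}$ and have the same linear parts as
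$g_1,\dots,g_w$. So $W_i\subset W_{i+1}$.

Each $z_l$ lifts to an element of some $\wt I_i$, and $\wt I_i\subset\fp$
because $I_i'$ is proper. The class of this lift in
$\fp/\fp^2=D\otimes_kR_1$ belongs to $W_N$ and reduces to $z_l$ modulo $t$.
These $c-1$ classes are independent modulo $t$, hence independent over $K$. This
contradicts $\dim W_N\le c-2$.
\end{proof}

For the second theorem we have to control all the initial forms in the generic
fiber. The following estimate is the main step. It does not assume that the
initial forms of the $a_i$ are a regular sequence.

\begin{lemma}\label{key}
Let $I\subset A'$ be a proper ideal of height $c$, and let
$a_1,\dots,a_{c-1}\in I$ be a regular sequence with $a_i\in\fn^{d_i}$. Put
$B=A'/(a_1,\dots,a_{c-1})$, and let $\iota:I\to B$ be the natural map. Assume
that
\[
\varepsilon:=d_1+\dots+d_{c-1}-b(I^*)\ge0 .
\]
Then every homomorphism $\psi:I\to B$ can be written as
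$\psi=\rho\iota+\theta$, where $\rho\in A'$ and
$\theta(I\cap\fn^j)\subset\fn^{j+\varepsilon}B$ for all $j$.
\end{lemma}

\begin{proof}
Consider the extended Rees algebra $P=A'[\fn T,T^{-1}]$, graded by $\deg T=1$,
and put $u=T^{-1}$. Then $P/uP=S$ and $P[u^{-1}]=A'[T,T^{-1}]$, and $u$ lies in
the unique maximal homogeneous ideal of $P$. Let
\[
J=\bigoplus_{j\in\mathbb Z}(I\cap\fn^j)T^j,\qquad N=P/J,\qquad
\Omega=\Ext^c_P(N,P),
\]
where $\fn^j=A'$ for $j\le0$. The element $u$ is regular on $N$, and
$N/uN=S/I^*$. Therefore we have a degree preserving injection
\[
\Omega/u\Omega\hookrightarrow\Ext^c_P(N,S)=\Ext^c_S(S/I^*,S).
\]
By the graded Nakayama lemma, $\Omega$ is generated in degrees $\ge-b(I^*)$.

Let $C_\bullet$ be the Koszul complex over $P$ on the elements
$a_iT^{d_i}\in J$, and let $\overline P=H_0(C_\bullet)$. The last term of this
complex is $C_{c-1}=P(-d_1-\dots-d_{c-1})$. Let $E^\bullet$ be a graded
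injective resolution of $P$. Then $E^\bullet\otimes C_\bullet$ is a bounded
below complex of graded injectives, quasi-isomorphic to $C_\bullet$. On
\[
\Hom_P(N,E^\bullet\otimes C_\bullet)=\Hom_P(N,E^\bullet)\otimes C_\bullet
\]
the Koszul differential is zero, because $J$ annihilates $N$. Hence the first
hyper-Ext module is
\[
\Ext^1_P(N,C_\bullet)=\bigoplus_{i=0}^{c-1}\Ext^{i+1}_P(N,P)\otimes C_i .
\]
The augmentation $C_\bullet\to\overline P$, applied to the last summand, gives a
degree preserving map
\begin{equation}\label{omega}
\Omega(-d_1-\dots-d_{c-1})\longrightarrow\Ext^1_P(N,\overline P)
=\Hom_P(J,\overline P)/P\iota ,
\end{equation}
where $\iota$ again denotes the natural map. After inverting $u$, the complex
$C_\bullet$ becomes a resolution of $B[T,T^{-1}]$, and the summands with $i<c-1$
vanish since $I$ has grade $c$. So (\ref{omega}) becomes an isomorphism.

The source of (\ref{omega}) is generated in degrees $\ge\varepsilon$.
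Consequently
\[
\Hom_P(J,\overline P)[u^{-1}]=\Hom_{A'}(I,B)[T,T^{-1}]
\]
is generated by $\iota$ together with homogeneous maps $J\to\overline P$ of
degree $\ge\varepsilon$. Set $T=1$. A homogeneous map of degree $\varepsilon'$
sends $(I\cap\fn^j)T^j$ into $\overline P_{j+\varepsilon'}$, whose image in $B$
is $\fn^{j+\varepsilon'}B$. The lemma follows.
\end{proof}

For the rest of this section we fix a subscheme $X$ of codimension $c$, whose
ideal has minimal generators of degrees $d_1\le\dots\le d_\mu$. We consider the
condition
\begin{equation}\tag{$*$}\label{star}
d_1+\dots+d_{c-1}\ge e(X)+n+1 .
\end{equation}
The next definition and lemma allow us to include the case of equality.

\begin{defn}
A homogeneous ideal $H\subset S$ is {\em of type $X$} if $S/H$ has a graded free
resolution, not necessarily minimal, with the same ranks and shifts as the
minimal free resolution of $R/I_X$, and if $b(H)\le b(I_X)$.
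\end{defn}

For example, $I_XS$ is of type $X$. If $H$ is of type $X$, then $S/H$ has
Hilbert function $h_X$, and $H$ is generated by forms of degrees
$d_1,\dots,d_\mu$.

\begin{lemma}\label{type}
Let $H$ be of type $X$, let $G\subset H$ be a homogeneous ideal, and let
$\gamma:H/G\to S/G$ be a homomorphism of degree zero. Let $\iota$ be the
inclusion. For all but finitely many $\tau\in K$, the map $\iota+\tau\gamma$ is
injective and its image is $H_\tau/G$ with $H_\tau$ of type $X$.
\end{lemma}

\begin{proof}
First regard $\tau$ as a variable, and work over $V=K[\tau]_{(\tau)}$. The map
$\iota+\tau\gamma$ is injective modulo $\tau$, so in each degree it is a split
injection of finite free $V$-modules. Its cokernel $Q$ is therefore flat over
$V$, with special fiber $S/H$. Hence the given resolution of $S/H$ lifts to a
graded free resolution $F_\bullet$ of $Q$ over $V\otimes_KS$.

These data are defined over $K[\tau]_f$ for some $f$ with $f(0)\neq0$. By
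generic flatness, for all but finitely many values of $\tau$ the map stays
injective and $F_\bullet$ specializes to a resolution of $S/H_\tau$. Each graded
piece of the dual of $F_\bullet$ is a complex of finite free
$K[\tau]_f$-modules, and only finitely many pieces of degree $<-b(I_X)$ are
nonzero. The $c$-th cohomology of these pieces vanishes at $\tau=0$. By
semicontinuity it vanishes for all but finitely many $\tau$, and then
$b(H_\tau)\le b(I_X)$.
\end{proof}

\begin{prop}\label{cone}
Assume \eqref{star}. Every subscheme $Y$ which is evenly linked to $X$ has an
admissible deformation whose generic fiber $I'$ is a proper ideal with
$(I')^*$ of type $X$. If \eqref{star} is strict, we can arrange that
$(I')^*=I_XS$.
\end{prop}

\begin{proof}
For $Y=X$ take the constant deformation. By Lemma~\ref{bil}, it suffices to show
that if $Y$ has such a deformation $\wt I$, then so does the result of a
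biliaison $\phi$ starting from $Y$.

Put $H=(I')^*$, and lift generators of $H$ to elements
$g_j\in I'\cap\fn^{d_j}$, $1\le j\le\mu$. These generate $I'$. Lift the regular
sequence of the biliaison by Lemma~\ref{general}. Since the $d_j$ are
nondecreasing, the ideal $\fa'=\wt\fa A'$ is generated by a regular sequence
$a_1,\dots,a_{c-1}$ with $a_i\in\fn^{d_i}$.

Give $B=A'/\fa'$ the $\fn$-adic filtration, and give $M=I'/\fa'$ the induced
filtration. Then $M\cap\fn^jB$ is the image of $I'\cap\fn^j$, and
\[
\gr B=S/G,\qquad \gr M=H/G,\qquad\text{where } G=(\fa')^* .
\]
Let $\Psi$ be a lift of $\phi$ as in Proposition~\ref{lift}(a), and let
$\psi:M\to B$ be its localization at $\fp$. Since $b(H)\le e(X)+n+1$,
Lemma~\ref{key} shows that $\psi$ respects the filtrations. It induces a map
$\gamma:H/G\to S/G$ of degree zero.

Choose a nonzero $\lambda\in tk[t]$ such that $\tau=1/\lambda$ satisfies the
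conclusion of Lemma~\ref{type}. Then $\Phi=\Psi+\lambda\iota$ is another lift of
$\phi$. Let $\wt J$ be the admissible deformation which it defines. Its generic
fiber satisfies
\[
J'/\fa'=(\iota+\tau\psi)(M)\subset\fn B .
\]
The associated graded map $\iota+\tau\gamma$ is injective. So for nonzero
$m\in M$ with initial form $m^*$, the initial form of $(\iota+\tau\psi)(m)$ is
$(\iota+\tau\gamma)(m^*)$. Therefore $(J')^*=H_\tau$, which is of type $X$.

If \eqref{star} is strict, then $\varepsilon\ge1$ in Lemma~\ref{key}, so
$\gamma$ is a scalar multiple of $\iota$. In this case $H_\tau=H$.
\end{proof}

\begin{fact}[Rees \cite{rees}]\label{reesthm}
In a formally equidimensional Noetherian local ring, a parameter ideal which has
the same multiplicity as the maximal ideal is a reduction of the maximal ideal.
This applies to every equidimensional quotient of a regular local ring.
\end{fact}

\begin{thm}\label{main}
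Assume \eqref{star}, and let $Y$ be a subscheme.
\begin{enumerate}
\item[(a)] If $Y$ is evenly linked to $X$, then
$\sum_{i\le j}h_Y(i)\ge\sum_{i\le j}h_X(i)$ for all $j$. In particular,
$\deg Y\ge\deg X$.
\item[(b)] If $Y$ is oddly linked to $X$, then
$\deg Y\ge d_1\cdots d_c-\deg X$.
\end{enumerate}
Assume moreover that \eqref{star} is strict and that $Y$ is evenly linked to
$X$.
\begin{enumerate}
\item[(c)] If $h_Y=h_X$, then $Y=X$.
\item[(d)] If $\deg Y=\deg X$, then $X_{\rm red}\subset Y$. If in addition $X$
is reduced, then $Y=X$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $q=n+1-c$. For (a), (c) and (d), let $\wt I$ be the deformation of $Y$ given
by Proposition~\ref{cone}, and set $N_j=\wt A/(\wt I+\fp^{j+1})$. This is a
finitely generated $D$-module, and
\[
\dim_kN_j/tN_j=\sum_{i\le j}h_Y(i),\qquad
\dim_KN_j\otimes_DK=\ell\bigl(A'/(I'+\fn^{j+1})\bigr)=\sum_{i\le j}h_X(i).
\]
This gives the first claim of (a). The second follows by comparing the
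coefficients of $j^q$.

For (c), the hypothesis implies that every $N_j$ is free over $D$. Let
$f\in(I_X)_j$. Since $(I')^*=I_XS$, we have $f\in I'+\fn^{j+1}$. So $f$ is zero
in $N_j\otimes K$, hence in $N_j$, hence in $N_j/tN_j$. This means that
$f\in I_Y$. Thus $I_X\subset I_Y$, and the two ideals are equal because
$h_X=h_Y$.

For (d), suppose that there is a point $p\in X\setminus Y$. A general linear
space of dimension $c-1$ through $p$ misses $Y$. Let $\fq$ be its ideal, which
is generated by $q$ linear forms. These are a system of parameters of $A/I_YA$,
of multiplicity $\deg Y$. Apply Lemma~\ref{length} to the modules
$\wt A/(\wt I+\fq^j\wt A)$. It shows that $\fq$ generates a parameter ideal of
$A'/I'$, and that
\[
\deg X=\mult(\fn;A'/I')\le\mult(\fq;A'/I')\le\deg Y=\deg X .
\]
By Remark~\ref{unmixed} and Fact~\ref{reesthm}, $\fq$ generates a reduction of
the maximal ideal of $A'/I'$. Hence its $q$ linear generators are a system of
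parameters of $\gr_\fn(A'/I')=S/I_XS$. This is impossible, as they all vanish at
$p$. So $X_{\rm red}\subset Y$. If $X$ is reduced, then $I_Y\subset I_X$ are
unmixed ideals of the same height and degree, and they coincide.

It remains to prove (b). Here $Y$ is directly linked, by a complete intersection
$\fc$, to a subscheme $Z$ which is evenly linked to $X$. Let $\wt I$ now be the
deformation of $Z$ given by Proposition~\ref{cone}. As in the proof of that
proposition, Lemma~\ref{general} with $r=c$ lifts $\fc$ to a complete
intersection $\wt\fc\subset\wt I$ such that $\wt\fc A'=(a_1,\dots,a_c)$ with
$a_i\in\fn^{d_i}$. Put $\wt C=\wt A/\wt\fc$ and $\wt J=\wt\fc:\wt I$.

The element $t$ is a nonzerodivisor on $\wt C$ and on
$\Ext^1_{\wt C}(\wt A/\wt I,\wt C)\cong\Ext^{c+1}_{\wt A}(\wt A/\wt I,\wt A)$.
Therefore the map
\[
\wt J/\wt\fc=\Hom(\wt A/\wt I,\wt C)\longrightarrow
\Hom(\wt A/\wt I,\wt C/t\wt C)=I_YA/\fc A
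\]
is surjective, and $\wt A/(\wt J,t)=A/I_YA$. Now take $\fn$-adic multiplicities,
in dimension $q$, in the exact sequence
\[
0\to\Hom(A'/I',\wt C_\fp)\to\wt C_\fp\to A'/\wt JA'\to0 .
\]
The middle term has multiplicity at least $d_1\cdots d_c$, because
$a_i\in\fn^{d_i}$. By Gorenstein duality at the minimal primes of $\wt C_\fp$,
the left term has the same multiplicity as $A'/I'$, namely $\deg X$. By
Lemma~\ref{length}, applied to the modules $\wt A/(\wt J+\fp^j)$, the right term
has multiplicity at most $\deg Y$. This proves (b).
\end{proof}

\section{Applications and Examples}

We first classify, up to CI-liaison in $\PP^n$, the non-ACM subschemes which
have codimension two in their linear span. We use the following form of Rao's
theorem.

\begin{fact}[\cite{rao}, \cite{nollet}]\label{raothm}
Two unmixed subschemes of codimension two in a projective space are evenly
linked if and only if the first syzygy modules of their ideals are {\em stably
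equivalent}, that is, isomorphic up to twist and graded free summands.
\end{fact}

\begin{cor}\label{span}
Let $X,Y\subset\PP^n$ be non-ACM subschemes which have codimension two in linear
subspaces $L$ and $L'$, respectively. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ and $Y$ are evenly (resp.\ oddly) linked in $\PP^n$.
\item[(b)] $L=L'$, and $X$ and $Y$ are evenly (resp.\ oddly) linked in $L$.
\end{enumerate}
In particular, two pairs of skew lines in $\PP^n$ are CI-linked if and only if
they span the same $\PP^3$.
\end{cor}

\begin{proof}
A link in $L$ becomes a link in $\PP^n$ when we add the equations of $L$. So (b)
implies (a).

Assume (a), and let $c$ be the common codimension. Each of $L,L'$ is defined by
$c-2$ independent linear forms, so $L=L'$ by Theorem~\ref{linear}. After linking
$Y$ once inside $L$ if necessary, we may assume that $X$ and $Y$ are evenly
linked. Join them by a chain of biliaisons.

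Let $r=\dim L$. The complete intersections in the chain have dimension $r-1$.
Choose a linear space of dimension $n-r-1$ which misses all of them and $L$, and
let $R'\subset R$ be the polynomial ring generated by its linear equations. Then
$R'\cong R/I_L$. For a biliaison $I/\fa\cong J/\fa$ in the chain, $R/\fa$ is a
finite Cohen--Macaulay $R'$-module of codimension one, so its first syzygy
module over $R'$ is free. The horseshoe lemma, applied to
$0\to I/\fa\to R/\fa\to R/I\to0$, shows that $\Syz_2^{R'}(R/I)$ is stably
equivalent to $\Syz_1^{R'}(I/\fa)$. The same holds for $J$. So the stable class
of the second syzygy module over $R'$ is constant along the chain, and (b)
follows from Fact~\ref{raothm}.

For the last statement, recall that pairs of skew lines are not ACM, and that
any two such pairs in $\PP^3$ are evenly linked, since their Hartshorne--Rao
modules are isomorphic.
\end{proof}

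We turn to the consequences of Theorem~\ref{main}.

\begin{cor}\label{torelli}
An even liaison class contains at most one subscheme for which \eqref{star} is
strict. In particular, it contains at most one nondegenerate subscheme $X$ of
codimension $c\ge\dim X+e(X)+4$.
\end{cor}

\begin{proof}
Two such subschemes have the same Hilbert function by Theorem~\ref{main}(a), so
they are equal by (c). In the second statement,
$d_1+\dots+d_{c-1}\ge2c-2>e(X)+n+1$.
\end{proof}

Recall that a curve $X$ has {\em maximal rank} if for every $j$ at least one of
$H^0(\cI_X(j))$ and $H^1(\cI_X(j))$ vanishes.

\begin{cor}\label{harris}
Let $X\subset\PP^n$, $n\ge4$, be a smooth connected nondegenerate curve of
degree $d$ and genus $g$. Assume that $X$ has maximal rank, that
$H^1(\cO_X(2))=0$, and that $(n+1)d-ng-n(n+1)\ge0$. Assume also that $n\ge7$ or
$d\ge24$. Let $Y\ne X$ be CI-linked to $X$. Then $\deg Y>d$. If
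$H^1(\cO_X(1))=0$, then also $p_a(Y)>g$.
\end{cor}

\begin{proof}
Put $s=d_1\ge2$ and $d_Y=\deg Y$. By maximal rank,
\begin{equation}\label{count}
\binom{s+n}{n}>sd+1-g\ge\Bigl(s-1-\frac1n\Bigr)d+n+2 .
\end{equation}
If $d\ge24$, this forces $s\ge4$ for $n=4$, and $s\ge3$ for $n=5,6$. So in all
cases $(n-2)s>n+2$. As $e(X)\le1$, the inequality \eqref{star} is strict. If $Y$
is evenly linked to $X$, Theorem~\ref{main} gives $d_Y>d$.

We claim that $s^{n-1}>2d$. For $(n,s)=(7,2)$ this holds because (\ref{count})
gives $d\le31$. In the other cases, by (\ref{count}) it is enough to have
\[
2\prod_{i=1}^n\Bigl(\frac1i+\frac1s\Bigr)=\frac{2}{s^n}\binom{s+n}{n}
\le\frac{s-1-1/n}{s}.
\]
The left side decreases and the right side increases with $n$ and with $s$. The
inequality holds for $(n,s)=(4,4)$, $(5,3)$ and $(8,2)$, and the claim follows.
If $Y$ is oddly linked to $X$, Theorem~\ref{main}(b) now gives
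\begin{equation}\label{odd}
d_Y\ge s^{n-1}-d>s^{n-1}/2>d .
\end{equation}

Now assume that $H^1(\cO_X(1))=0$, and put $f(j)=h^1(\cI_X(j))$. Then $f(j)=0$
for $j\le0$ and for $j\ge s$, while
$f(j)=jd+1-g-\binom{j+n}{n}$ for $1\le j\le s-1$. Riemann--Roch on $Y$ gives
\[
jd_Y+1-p_a(Y)\le h^0(\cO_Y(j))\le\binom{j+n}{n}+h^1(\cI_Y(j)).
\]
Hence
\begin{equation}\label{genus}
p_a(Y)-g\ge j(d_Y-d)+f(j)-h^1(\cI_Y(j))\qquad(1\le j\le s-1).
\end{equation}
A direct link replaces the Hartshorne--Rao module of a curve by a shift of its
$k$-dual (\cite{book}, Chapter 5). In the even case, therefore,
$h^1(\cI_Y(j))=f(j-\delta)$ for some $\delta$. We get $p_a(Y)>g$ from
(\ref{genus}) by taking $j=1$ if $\delta\ge0$, and $j=s-1$ if $\delta<0$.

In the odd case take $j=s-1$. We have $h^1(\cI_Y(s-1))=f(i)$ for some $i$. If
$f(i)=0$ we are done, so assume that $1\le i\le s-1$. Since $n\ge4$ and
$s\ge2$, the inequality (\ref{odd}) gives
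\[
\binom{s+n-2}{n-1}=s^{n-1}\prod_{l=1}^{n-1}\frac{s+l-1}{ls}
\le\frac34\cdot\frac23\,s^{n-1}<d_Y .
\]
It follows that
\[
f(i)-f(s-1)=\sum_{l=i+1}^{s-1}\left(\binom{l+n-1}{n-1}-d\right)
\le(s-1-i)(d_Y-d).
\]
So (\ref{genus}) yields $p_a(Y)-g\ge i(d_Y-d)>0$.
\end{proof}

\begin{rmk}
Suppose that $k$ has characteristic zero and that $(n+1)d-ng-n(n+1)\ge0$. A
{\em general Brill--Noether curve} is a general curve of genus $g$ embedded in
$\PP^n$ by a general linear series of degree $d$. It has maximal rank by
Larson's theorem \cite{larson}. It satisfies $H^1(\cO_X(2))=0$ by the
Gieseker--Petri theorem \cite{gieseker}, and $H^1(\cO_X(1))=0$ if $d\ge g+n$.
Thus Corollary~\ref{harris} gives the statement in the introduction.

For $n\ge4$, only finitely many triples $(d,g,n)$ are excluded from the
assertion about degrees. Some exclusion is needed, since three general quadrics
link a rational normal quartic in $\PP^4$ to another curve of degree four. We
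have not determined the exact list of exceptions, and we make no claim about the
genus when $\cO_X(1)$ is special.
\end{rmk}

Every scheme of codimension $c$ defined by the maximal minors of a homogeneous
$p\times(p+c-1)$ matrix is Gorenstein linked to a complete intersection
\cite{KMMNP}. For CI-liaison the picture is very different.

\begin{cor}
Fix $c\ge3$. Consider the subschemes of codimension $c$ in $\PP^n$ defined by
the maximal minors of a $p\times(p+c-1)$ matrix whose entries are forms of one
positive degree, where $p\ge2$ and $(p,c)\ne(2,3)$. No two distinct such
subschemes are CI-linked.
\end{cor}

\begin{proof}
Let $X$ be one of them, with entries of degree $a$. By the Eagon--Northcott
resolution, all the $d_i$ equal $pa$, and
\[
b(I_X)=(p+c-1)a,\qquad\deg X=\binom{p+c-1}{c}a^c .
\]
Since $(c-2)(p-1)>1$, the inequality \eqref{star} is strict. So
Corollary~\ref{torelli} excludes even linkage.

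The ratio $\deg X/(pa)^c=\prod_{i=1}^c(p+i-1)/(ip)$ does not increase with $p$
or with $c$. It equals $10/27$ for $(p,c)=(3,3)$ and $5/16$ for $(p,c)=(2,4)$,
so it is always less than $1/2$. By Theorem~\ref{main}(b), every subscheme oddly
linked to $X$ has larger degree than $X$. If two of our subschemes were oddly
linked, each would have larger degree than the other.
\end{proof}

\begin{example}
The second statement of Corollary~\ref{torelli} applies to nondegenerate unions
of skew lines in $\PP^n$ for $n\ge4$, where $e=-2$. It applies to rational
normal curves of degree at least $5$, where $e=-1$, and to canonical curves of
genus at least $8$, where $e=1$. No two distinct curves from this list are
evenly linked.
\end{example}

\begin{example}
Let $X\subset\PP^n$ be a set of $N$ points with
$h_X(j)=\min\{N,\binom{j+n}{n}\}$ for all $j\ge0$. Then $e(X)\le d_1-1$, so
\eqref{star} is strict as soon as $(n-2)d_1>n$. This holds for $N\ge20$ in
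$\PP^3$, for $N\ge15$ in $\PP^4$, and for $N\ge n+1$ if $n\ge5$. In these
ranges, every other scheme evenly linked to $X$ has length greater than $N$.
\end{example}

\begin{example}\label{sharp}
Fix a linear subspace $\PP^3\subset\PP^n$, and let $c=n-1$. For two skew lines
in this subspace, both sides of \eqref{star} equal $n-1$. All such pairs are
evenly linked, so parts (c) and (d) of Theorem~\ref{main} need the strict
inequality. For a twisted cubic in this subspace, the left side of \eqref{star}
is $n-1$ and the right side is $n$. The twisted cubic is evenly linked to a
line, so part (a) fails if \eqref{star} is weakened by one.
\end{example}

\end{document}
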